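\documentclass[english]{scrartcl}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage[a4paper]{geometry}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[colorlinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand\R{\mathbb{R}}
\newcommand\T{\mathbb{T}}
\newcommand\C{\mathbb{C}}
\newcommand\eps{\varepsilon}
\newcommand\pa{\partial}
\newcommand\D{\mathbf{D}}
\newcommand\cU{\mathcal{U}}
\newcommand\cB{\mathcal{B}}
\newcommand\cC{\mathcal{C}}
\newcommand\cD{\mathcal{D}}
\newcommand\cE{\mathcal{E}}
\newcommand\dd{\,\mathrm{d}}
\newcommand\ddt{\frac{\mathrm{d}}{\mathrm{d}t}}

\begin{document}

\title{Validity and failure of the hydrostatic limit for the free-surface Euler system with strong shear}
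\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The hydrostatic free-surface Euler system, or Benney system, is the formal shallow-water limit of the Euler equations when the vorticity is of order one. We justify this limit in Sobolev spaces, in one horizontal dimension, for flows of arbitrary amplitude over an arbitrary smooth bottom. The assumption is that the velocity profile has nonzero curvature and that the shear weakens towards the surface. The Euler solutions then have a lifespan independent of the aspect ratio $\eps$ and converge at the rate $\eps^2$. The assumption is generically necessary: for an open and dense set of the remaining shear flows, perturbations smaller than any given power of $\eps$ displace the surface by an amount of order one in a time $O(\eps|\log\eps|)$. Many of these flows are hyperbolic in the sense of Teshukov, so hyperbolicity does not imply that the model is valid. The proofs rely on an energy whose weight vanishes on the free surface, and on a spectral instability theorem for non-monotonic profiles.
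\end{abstract}
\textsf{\textbf{MSC classes}}\quad 35Q31, 35R35, 35B25, 76B15, 76E05, 76E30

\tableofcontents

\section{Introduction}

Long waves on a layer of ideal fluid are usually modeled by neglecting the vertical acceleration, so that the pressure becomes hydrostatic. For irrotational flows this leads to the Saint-Venant equations. Their derivation from the Euler equations, as the ratio $\eps$ of the depth to the wavelength goes to zero, was justified in Sobolev spaces by Alvarez-Samaniego and Lannes \cite{AL} and by Iguchi \cite{Iguchi}. Castro and Lannes \cite{CL} extended this result to rotational flows whose vertical shear is of order $\eps$, for which the limit is still columnar. When the horizontal velocity varies by an amount of order one between the bottom and the surface, the formal limit is the system introduced by Benney in 1973 \cite{Benney}. To our knowledge it has never been justified at finite regularity, and strong currents are listed in the survey \cite{Lannes} among the situations that the existing theory does not reach.
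\medskip

The work on the Benney system has instead concentrated on its hyperbolicity. In the semi-Lagrangian coordinates of Zakharov \cite{Zakharov} it is a quasilinear system with operator coefficients, for which Teshukov \cite{Teshukov} developed a theory of characteristics. Chesnokov, El, Gavrilyuk and Pavlov \cite{CEGP} showed that monotonic profiles without inflection point are hyperbolic in this sense. Di Martino, El Hassanieh, Godlewski, Guillod and Sainte-Marie \cite{DEGGS}, whose paper is our starting point, determined the whole spectrum of the operator. They proved that it is real for monotonic profiles satisfying a condition of Rayleigh or Fj{\o}rtoft type. These results describe the stability of the model. They leave open whether its solutions approximate those of the Euler equations.

Between two rigid walls this question is better understood. For convex or concave profiles, local solutions were constructed by Brenier \cite{Brenier1} and by Masmoudi and Wong \cite{MW}, and the limit was justified in \cite{Grenier1,Brenier2,MW}. Near some other profiles the hydrostatic equations are ill-posed \cite{Renardy,HN}; see also \cite{BCE} for the failure of the limit in a stratified fluid. A free surface adds gravity waves of all wavelengths. Those whose length is comparable to the depth are not described by the hydrostatic model, and they can resonate with the current \cite{MSY,HL,RR,YW,LZ}.
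\medskip

This paper decides the question with a free surface, up to a nowhere dense set of profiles. First, we justify the Benney system for all flows with
\begin{equation}\label{eq:criterion}
\pa_z^2u\neq0\qquad\text{and}\qquad \pa_zu\,\pa_z^2u\le0 .
\end{equation}
This is the shape of a river current, and it includes the half-parabola with no shear at the surface. No smallness is required of the waves, of the vorticity or of the topography. Secondly, we prove that the limit fails near every shear flow which has a growing mode for the Euler equations, whatever its wavelength. Thirdly, we show that a generic profile violating \eqref{eq:criterion} has such a mode. For monotonic profiles this last fact is a theorem of Liu and Zeng \cite{LZ}, and we prove it for non-monotonic ones. As a consequence, the limit fails for the profile $u=\mathrm{e}^z$ and for all the uniformly monotonic profiles of Fj{\o}rtoft type in \cite{DEGGS}, although their hydrostatic spectrum is real.

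The difficulty in the first result is that the energy of a perturbation controls its vertical velocity only up to a factor $\eps^{-1}$. The Reynolds stress therefore produces a growth rate of order $\eps^{-1}$. Following an idea which goes back to Arnold \cite{Arnold} and is used in \cite{Grenier1,Brenier2,MW}, we cancel this stress with a weighted norm of the vorticity. The weights of those papers would leave an uncontrolled term on the free surface. We use a weight which vanishes there, and \eqref{eq:criterion} is the condition for it to be nonnegative. We then show that the nonlinear estimates close without loss of derivatives in spite of this degeneracy.
\medskip

Section~\ref{sec:results} presents the equations and the results. Section~\ref{sec:uniform} contains the weighted energy inequality (Proposition~\ref{prop:linear}) and the proofs of the uniform lifespan (Theorem~\ref{thm:uniform}) and of the convergence (Theorem~\ref{thm:conv}). Section~\ref{sec:failure} proves the failure of the limit near unstable shear flows (Theorem~\ref{thm:failure}). Section~\ref{sec:spectrum} establishes the instability of non-monotonic profiles (Theorem~\ref{thm:nonmono}) and the classification (Theorem~\ref{thm:dichotomy}). Some standard inequalities are collected in Appendix~\ref{sec:appendix}. All the results concern one periodic horizontal variable.

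\section{Hydrostatic limit of the free-surface Euler system}\label{sec:results}

In this section we introduce the two systems and state the results. The proofs are given in the following sections.

\subsection{Free-surface Euler system in shallow water}

Let $\T=\R/2\pi\mathbb{Z}$, $g>0$ and $z_b\in C^\infty(\T)$. The fluid occupies the region $z_b(x)<z<\eta(t,x)$, its depth is $h=\eta-z_b>0$, and its velocity is $(u,w)$. We denote by $p$ the sum of the pressure and of $gz$. In shallow-water variables, with $\eps\in(0,1]$, the Euler system reads
\begin{equation}\label{eq:euler}
\left\{
\begin{aligned}
\pa_tu+u\pa_xu+w\pa_zu+\pa_xp&=0,\\
\eps^2(\pa_tw+u\pa_xw+w\pa_zw)+\pa_zp&=0,\\
\pa_xu+\pa_zw&=0,\\
\pa_t\eta+u\pa_x\eta=w,\qquad p&=g\eta&&\text{on }z=\eta,\\
uz_b'&=w&&\text{on }z=z_b.
\end{aligned}
\right.
\end{equation}
For $\eps=0$ one has $p=g\eta$ everywhere, and \eqref{eq:euler} is the \emph{Benney system}. In both cases $w=-\pa_x\int_{z_b}^zu\dd z'$, so the initial data consist of a pair $(\eta_0,u_0)$. The vorticity, which is transported by the flow, and the Taylor coefficient are
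\[
\omega=\pa_zu-\eps^2\pa_xw,\qquad a=g-\pa_zp|_{z=\eta}.
\]

A function on the fluid domain is identified with a function on $S=\T\times(0,1)$ through $z=z_b+\sigma h$, $\sigma\in(0,1)$. In the statements below, two flows are compared at the same value of $(x,\sigma)$. The norms of $H^n(S)$ and $H^n(\T)$ are written $\|\cdot\|_n$ and $|\cdot|_n$.

We use the classical local theory, in its horizontally periodic version, only in the following form: \emph{for fixed $\eps>0$, smooth data with $h>0$ and $a>0$ generate a unique smooth solution of \eqref{eq:euler} for a short time}. We refer to \cite{Lindblad,CS}, to \cite{CL,WZZZ} for a layer of finite depth with gravity, and to \cite{Melinand} for a variable bottom.

\subsection{Validity of the limit}

By the symmetry $(x,u)\mapsto(-x,-u)$, it suffices to treat the concave case of \eqref{eq:criterion}. The second inequality then only has to be imposed at the surface.

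\begin{definition}
Let $s\ge6$ be an integer and $M\ge1$. Smooth data $(\eta_0,u_0)$ are $(M,\eps)$-admissible if
\[
|\eta_0|_s+\|(u_0,\eps w_0)\|_s+\|\omega_0\|_s\le M,\qquad h_0\ge\frac1M,\qquad\pa_z\omega_0\le-\frac1M,\qquad\omega_0|_{z=\eta_0}\ge-M\eps .
\]
\end{definition}

\begin{theorem}\label{thm:uniform}
There exist $T,K,\eps_0>0$, depending only on $s,M,g,z_b$, with the following property. For $0<\eps\le\eps_0$ and $(M,\eps)$-admissible data, the solution of \eqref{eq:euler} is smooth on $[0,T]$, where it satisfies
\[
|\eta|_s+\|(u,\eps w)\|_s\le K,\qquad h\ge 1/K,\qquad\pa_z\omega\le-1/K.
\]
\end{theorem}

The convergence holds on any time interval on which the hydrostatic solution remains regular and concave.

\begin{theorem}\label{thm:conv}
Let $T>0$ be arbitrary, and let $(\bar\eta,\bar u)\in L^\infty(0,T;H^s(\T)\times H^s(S))$ be a solution of the Benney system with $\bar h\ge1/M$ and $\pa_z^2\bar u\le-1/M$. There exist $K,\eps_0>0$ with the following property. If $(\eta_0,u_0)$ is $(M,\eps)$-admissible, if
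\[
\delta=|\eta_0-\bar\eta(0)|_2+\|u_0-\bar u(0)\|_2,
\]
and if $\delta+\eps\le\eps_0$, then the solution of \eqref{eq:euler} is smooth on $[0,T]$. On this interval $|\eta|_s+\|(u,\eps w)\|_s\le K$ and
\begin{equation}\label{eq:rate}
|\eta-\bar\eta|_0+\|u-\bar u\|_0+\eps\|w-\bar w\|_0\le K(\delta+\eps^2).
\end{equation}
\end{theorem}

The existence of the hydrostatic solution does not have to be assumed.

\begin{corollary}\label{cor:fixed}
Let $(\eta_0,u_0)$ be smooth, independent of $\eps$, and satisfy \eqref{eq:criterion} in the closure of the fluid domain. Then the Benney system and, for all small $\eps$, the Euler system \eqref{eq:euler} have solutions with these data on a common interval $[0,T]$, and \eqref{eq:rate} holds with $\delta=0$.
\end{corollary}

\subsection{Failure of the limit}

We now take $z_b=0$. Every profile $\cU\in C^\infty([0,1])$ defines a shear flow $(\eta,u,w)=(1,\cU(z),0)$, which solves \eqref{eq:euler} for all $\eps\ge0$.

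\begin{definition}
The profile $\cU$ is unstable if there exist $k>0$, $c\in\C$ with $\Im c>0$, and $\Psi\not\equiv0$ such that
\begin{gather}
(\cU-c)(\Psi''-k^2\Psi)=\cU''\Psi\quad\text{on }(0,1),\qquad\Psi(0)=0,\label{eq:rayleigh}\\
(\cU-c)^2\Psi'=\bigl(g+\cU'(\cU-c)\bigr)\Psi\quad\text{at }z=1.\label{eq:rayleigh_bc}
\end{gather}
\end{definition}

For $k=0$ these equations reduce to $\int_0^1g(\cU-c)^{-2}\dd z=1$, which is the equation for the hydrostatic eigenvalues studied in \cite{Teshukov,CEGP,DEGGS}.

\begin{theorem}\label{thm:failure}
Let $\cU$ be unstable. There exist $\kappa>0$ and a sequence $\eps\to0$ such that, for every $n\in\mathbb{N}$ and all small $\eps$ in this sequence, \eqref{eq:euler} has a smooth solution on an interval $[0,t_\eps]$ with $t_\eps\le C_n\eps|\log\eps|$ and
\[
|\eta_0-1|_n+\|u_0-\cU\|_n+\|w_0\|_n\le\eps^n,\qquad|\eta(t_\eps)-1|_0\ge\kappa,\qquad|\eta(t_\eps)|_1\ge\kappa/\eps .
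\]
\end{theorem}

Thus the convergence and the uniform bounds both fail. The last result shows that Theorems~\ref{thm:conv} and~\ref{thm:failure} are complementary.

\begin{theorem}\label{thm:dichotomy}
Let $g>0$ be fixed.
\begin{enumerate}
\item The set of profiles with $\cU'\cU''<0$ on $[0,1]$ and the set of unstable profiles are open and disjoint, and their union is dense in $C^\infty([0,1])$.
\item If $\cU''$ does not vanish on $[0,1]$, then $\cU$ is unstable if and only if it violates \eqref{eq:criterion}, that is, if and only if $\cU'(1)\cU''(1)>0$.
\end{enumerate}
\end{theorem}

\begin{remark}
Let $\cU'>0$ on $[0,1]$. By \cite[Proposition~4.9]{DEGGS}, the hydrostatic spectrum is real in three cases: $\cU''<0$; $\cU''>0$; and $\cU''(\cU-\cU(z_c))>0$ away from some interior point $z_c$. In the first case the limit holds. In the other two $\cU'(1)\cU''(1)>0$, so the limit fails by Theorem~\ref{thm:failure} and Theorem~\ref{thm:LZ} below.
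\end{remark}

\begin{remark}
We make no claim for the nowhere dense set of profiles that are neither unstable nor covered by \eqref{eq:criterion}. It contains the constant and the linear profiles.
\end{remark}

\section{Uniform estimates and convergence}\label{sec:uniform}

The aim of this section is to prove Theorems~\ref{thm:uniform} and~\ref{thm:conv}. Both follow from one energy inequality for the linearized system. We apply it first to the derivatives of a solution and then to the difference of two solutions.

\subsection{Formulation on a fixed domain}

Let $\zeta=z_b+\sigma h$. From now on $\pa_t,\pa,\pa_\sigma$ are the derivatives in the variables $(t,x,\sigma)$. The derivatives in the physical variables are the commuting operators
\[
D_z=h^{-1}\pa_\sigma,\qquad D_x=\pa-(\pa\zeta)D_z,\qquad D_t=\pa_t-(\pa_t\zeta)D_z,
\]
and the material derivative is
\[
\D=D_t+uD_x+wD_z=\pa_t+u\pa+\theta\pa_\sigma,\qquad h\theta=w-\pa_t\zeta-u\pa\zeta .
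\]
With $v=(u,\eps w)$ and $\nabla_\eps=(D_x,\eps^{-1}D_z)$, the momentum equations read $\D v+\nabla_\eps p=0$. Incompressibility and the kinematic conditions give $\theta=0$ at $\sigma=0,1$, and
\begin{equation}\label{eq:kin}
w=u\pa\zeta-\pa\Bigl(h\int_0^\sigma u\Bigr),\qquad\pa_th=-\pa\Bigl(h\int_0^1u\Bigr),\qquad h\pa_\sigma\theta=-\pa_th-\pa(hu).
\end{equation}
The transport and Green formulas take the form
\begin{equation}\label{eq:green}
\ddt\int_ShF=\int_Sh\,\D F,\qquad\int_Sh(D_xF_1+D_zF_2)=\Bigl[\int_\T(F_2-F_1\pa\zeta)\Bigr]_{\sigma=0}^{\sigma=1}.
\end{equation}
Incompressibility and the definition of $\omega$ also give
\begin{equation}\label{eq:divcurl}
D_zw=\pa\zeta\,D_zu-\pa u,\qquad\bigl(1+\eps^2(\pa\zeta)^2\bigr)D_zu=\omega+\eps\pa(\eps w)+\eps^2\pa\zeta\,\pa u .
\end{equation}
Hence there are smooth functions $A_1,A_2$ of $(h,\pa\zeta,\eps)$ such that
\begin{equation}\label{eq:normal}
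\pa_\sigma v=A_1\pa v+A_2\,\omega .
\end{equation}

Throughout the section we consider a smooth solution such that
\begin{equation}\label{eq:H1}
|\eta|_{s-1}+\|v\|_{s-1}\le L,\qquad h\ge1/L,
\end{equation}
and we put $N=1+|\eta|_s+\|v\|_s$. The constants $C$, and those implicit in $O(\cdot)$, depend on $L,M,s,g,z_b$, but not on $\eps$ or $N$.

We say that $F$ is \emph{of class $n$} if $\|F\|_{n-1}\le C$ and $\|F\|_n\le CN$. For $n\ge3$ these functions form an algebra, and a spatial derivative lowers the class by one. The functions $\zeta,h,h^{-1},v$ are of class $s$. By \eqref{eq:kin}, the functions $w,\pa_th,\theta,\pa_\sigma\theta$ are of class $s-1$, and so is $\omega$.

\begin{lemma}\label{lem:pressure}
The functions $\nabla_\eps p$ and $\pa_tv$ are of class $s-1$. Moreover $\|p\|_s\le CN$, $\|p-g\eta\|_{s-2}\le C\eps$, and $|a-g|+|\pa_ta|+|\pa a|\le C\eps$ pointwise.
\end{lemma}

\begin{proof}
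Let $q=p-g\eta$ and $F=-(uD_x+wD_z)v-g(\pa\eta,0)$, so that $\nabla_\eps q-F=-D_tv$. The field $(D_tu,D_tw)$ is divergence-free and tangent to the bottom. Hence
\begin{equation}\label{eq:weak}
\int_Sh(\nabla_\eps q-F)\cdot\nabla_\eps\phi=0\qquad\text{whenever }\phi|_{\sigma=1}=0 .
\end{equation}
We have $\nabla_\eps q=\Lambda X$, where
\[
X=(\pa q,\eps^{-1}\pa_\sigma q),\qquad\Lambda=\begin{pmatrix}1&-\eps\pa\zeta/h\\0&1/h\end{pmatrix}.
\]
Lemma~\ref{lem:elliptic} applies with $A=h\Lambda^T\Lambda$ and $G=h\Lambda^TF$, which are of class $s-1$. It shows that $X$ is of class $s-1$. This gives the bounds on $p$, on $a-g$ and on $\pa a$, and then the bound on $\pa_tv=-u\pa v-\theta\pa_\sigma v-\nabla_\eps p$.

It follows from \eqref{eq:kin} that $\pa_tA$ and $\pa_tG$ are bounded in $H^{s-3}$. The function $\pa_tq$ solves the same elliptic problem with $G$ replaced by $\pa_tG-(\pa_tA)X$. Thus $\|\pa_tX\|_2\le C$, which gives the bound on $\pa_ta$.
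\end{proof}

\subsection{A weighted energy for the linearized system}

We consider functions $U,W,P$ on $S$ and $Y$ on $\T$ such that, with $V=(U,\eps W)$,
\begin{equation}\label{eq:lin}
\left\{
\begin{aligned}
\D V+(UD_x+WD_z)v+\nabla_\eps P&=f,\\
D_xU+D_zW&=r,\\
\pa_tY+u\pa Y=W-U\pa\eta+f_1,\qquad P&=\tilde aY&&\text{at }\sigma=1,\\
W-z_b'U&=f_0&&\text{at }\sigma=0.
\end{aligned}
\right.
\end{equation}
Here $\tilde a$ is either $a$ or $g$, and we assume $\tilde a\ge1/L$. The natural energy is
\[
E_0=\frac12\int_Sh|V|^2+\frac12\int_\T\tilde aY^2 .
\]
We multiply the first equation by $hV$ and the equation for $Y$ by $\tilde aY$, and use \eqref{eq:green}. The two surface terms containing $W-U\pa\eta$ cancel. Since
\[
V\cdot(UD_x+WD_z)v=\omega UW+2\eps^2UWD_xw+(U^2-\eps^2W^2)D_xu,
\]
we obtain
\begin{equation}\label{eq:E0}
\ddt E_0=-\int_Sh\omega UW+\int_ShPr+\int_{\sigma=0}Pf_0+O\bigl(E_0+\|f\|_0^2+|f_1|_0^2\bigr).
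\end{equation}

The first term on the right is only bounded by $CE_0/\eps$. To remove it we assume
\begin{equation}\label{eq:H2}
D_z\omega\le-1/L\quad\text{in }S,\qquad\omega+M\eps\ge0\quad\text{at }\sigma=1 .
\end{equation}
The second condition is propagated in time, since $\pa_t\omega+u\pa\omega=0$ at $\sigma=1$. We define
\[
b=-h\int_\sigma^1(\omega+M\eps)\dd\sigma',\qquad m=\frac{b}{D_z\omega}.
\]
Thus $b=0$ at the surface, $D_zb=\omega+M\eps$, and $b$ and $D_xb$ are bounded. For $\eps=0$, the function $b$ is the velocity relative to the surface.

\begin{lemma}\label{lem:weight}
Under \eqref{eq:H1} and \eqref{eq:H2}, one has $(1-\sigma)^2/C\le m\le C$, $|b|\le Cm$ and $|\D m|\le Cm$.
\end{lemma}

\begin{proof}
Let $G=-b/h$. By \eqref{eq:H2} we have $\omega+M\eps\ge(1-\sigma)/L^2$, so that $G\ge(1-\sigma)^2/(2L^2)$. This gives the first two claims. Using $\D\omega=0$, we compute
\[
\D G=-\theta(\omega+M\eps)+\int_\sigma^1\Bigl(\bigl(u(\sigma)-u(\sigma')\bigr)\pa\omega(\sigma')-\theta(\sigma')\pa_\sigma\omega(\sigma')\Bigr)\dd\sigma' .
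\]
Now $|\theta|\le C(1-\sigma)$ and $0\le(1-\sigma)(\omega+M\eps)\le G+C(1-\sigma)^2$. Hence $|\D G|\le CG$. Finally, $\D h$ and $\D D_z\omega=-D_zu\,D_x\omega-D_zw\,D_z\omega$ are bounded.
\end{proof}

\begin{proposition}\label{prop:linear}
Assume \eqref{eq:H1}, \eqref{eq:lin} and \eqref{eq:H2}, and let $\Omega$ satisfy
\begin{equation}\label{eq:linvort}
\D\Omega+UD_x\omega+WD_z\omega=f_\omega,\qquad D_zU-\eps^2D_xW=\Omega+\rho .
\end{equation}
Then $E=E_0+\frac12\int_Shm\Omega^2$ satisfies
\begin{multline*}
\ddt E\le C\bigl(E+\|f\|_0^2+\|r\|_0^2+\|\rho\|_0^2+\|\sqrt m\,f_\omega\|_0^2+|f_0|_0^2+|f_1|_0^2\bigr)\\
+\int_ShPr+\int_ShbW\rho+\int_{\sigma=0}Pf_0 .
\end{multline*}
\end{proposition}

\begin{proof}
Let $Z$ be the quantity in parentheses, and $\Gamma=\Omega+\rho$. Since $mD_z\omega=b$, Lemma~\ref{lem:weight} gives
\begin{equation}\label{eq:enstrophy}
\ddt\,\frac12\int_Shm\Omega^2=-\int_ShbW\Gamma+\int_ShbW\rho+O(Z).
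\end{equation}
With $e=\frac12(U^2-\eps^2W^2)$, we have the two identities
\[
W\Gamma=D_z(UW)+D_xe-Ur,\qquad U\Gamma=D_ze-\eps^2D_x(UW)+\eps^2Wr .
\]
We multiply them by $hb$ and use \eqref{eq:green}. There is no surface term, because $b$ vanishes at $\sigma=1$. This gives
\begin{align}
\int_ShbW\Gamma&=-\int_Sh\omega UW-\int_{\sigma=0}b\,(UW-z_b'e)+O(Z),\label{eq:stress}\\
\int_ShbU\Gamma&=-\int_{\sigma=0}b\,(e+\eps^2z_b'UW)+O(Z).\label{eq:rellich}
\end{align}
At $\sigma=0$ we have $-b\ge1/C$ and $W=z_b'U+f_0$, so that
\[
2(e+\eps^2z_b'UW)=\bigl(1+\eps^2(z_b')^2\bigr)U^2-\eps^2f_0^2 .
\]
The left side of \eqref{eq:rellich} is $O(Z)$ because $|b|\le C\sqrt m$. Hence $\int_{\sigma=0}U^2\le CZ$, and the boundary term in \eqref{eq:stress} is $O(Z)$. When \eqref{eq:E0} and \eqref{eq:enstrophy} are added, the integrals of $h\omega UW$ cancel by \eqref{eq:stress}.
\end{proof}

\subsection{Estimates of the derivatives}

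We use the good unknown of Alinhac \cite{Alinhac}, as is done for free-surface flows in \cite{MR,CL}:
\[
F^\sharp=\pa^sF-(\pa^s\zeta)D_zF .
\]
Apply Leibniz' rule to $\pa_\sigma F=hD_zF$, to $\pa F=D_xF+\pa\zeta\,D_zF$ and to $\pa_tF=D_tF+\pa_t\zeta\,D_zF$. For $j\in\{t,x,z\}$ this gives
\begin{equation}\label{eq:commD}
D_jF^\sharp=(D_jF)^\sharp+\cC_j(F),\qquad\cC_j(F)=\sum_{l=1}^{s-1}\binom sl(D_j\pa^l\zeta)\,\pa^{s-l}D_zF .
\end{equation}
Consequently
\begin{gather}
\D F^\sharp+u^\sharp D_xF+w^\sharp D_zF=(\D F)^\sharp+\cB(F),\label{eq:commM}\\
\cB(F)=\sum_{l=1}^{s-1}\binom sl\Bigl((\D\pa^l\zeta-\pa^lw)\,\pa^{s-l}D_zF-\pa^lu\,\pa^{s-l}D_xF\Bigr).\notag
\end{gather}

\begin{lemma}\label{lem:good}
The functions $(U,W,P,Y,\Omega)=(u^\sharp,w^\sharp,p^\sharp,\pa^s\eta,\omega^\sharp)$ satisfy \eqref{eq:lin} with $\tilde a=a$, and \eqref{eq:linvort}. Under \eqref{eq:H1} one has
\begin{gather}
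\|f\|_0+\|r\|_0+\|\rho\|_0+|f_0|_0+|f_1|_0\le CN,\qquad\Bigl|\int_ShPr\Bigr|+\Bigl|\int_{\sigma=0}Pf_0\Bigr|\le CN^2,\label{eq:sources}\\
N\le C\bigl(1+\|V\|_0+|Y|_0+\|\omega\|_{s-1}\bigr),\qquad\ddt\|\omega\|_{s-1}^2\le CN^2.\label{eq:coercive}
\end{gather}
\end{lemma}

\begin{proof}
By \eqref{eq:commD} and \eqref{eq:commM}, the interior equations hold with
\begin{align*}
f&=\cB(v)+\bigl(\cC_x(p),\eps^{-1}\cC_z(p)\bigr),&r&=\cC_x(u)+\cC_z(w),\\
f_\omega&=\cB(\omega),&\rho&=\cC_z(u)-\eps\,\cC_x(\eps w).
\end{align*}
At $\sigma=1$ we have $P=gY-YD_zp=aY$. By \eqref{eq:divcurl},
\[
\pa^sw-\pa\zeta\,\pa^su=W-U\pa\zeta-\pa^s\zeta\,\pa u .
\]
Applying $\pa^s$ to the two kinematic conditions, we therefore get the boundary equations with
\[
f_1=-Y\pa u-\sum_{l=1}^{s-1}\binom sl\pa^lu\,\pa^{s-l}\pa\eta,\qquad f_0=\pa^sz_b\,\pa u+\sum_{l=0}^{s-1}\binom sl\pa^lu\,\pa^{s-l}z_b' .
\]

The functions $D_xv$, $D_zv$, $D_zw=-D_xu$ and $\eps^{-1}D_zp$ are of class $s-1$. So every term of $f$, $r$ and $\rho$ is a bounded function times $\pa^lF\,\pa^{s-l}G$, where $1\le l\le s-1$ and $F,G$ are of class $s-1$. By \eqref{eq:product} its $L^2$ norm is at most $CN$. The same argument applies to $f_1$, since the trace of $u$, seen as a function independent of $\sigma$, is of class $s-1$. From $\|p\|_s+\|u\|_s\le CN$ and the trace theorem we get
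\[
\|P\|_0+\bigl|P|_{\sigma=0}\bigr|_{-1/2}+|f_0|_{1/2}\le CN .
\]
This proves \eqref{eq:sources}.

Next, $|\eta|_s\le C(1+|Y|_0)$ and $\|\pa^sv\|_0\le\|V\|_0+C(1+|Y|_0)$. By \eqref{eq:normal},
\[
\|\pa_\sigma v\|_{s-1}\le C\bigl(\|\pa v\|_{s-1}+\|\omega\|_{s-1}+1+|\eta|_s\bigr),
\]
and \eqref{eq:interp} yields the bound on $N$. The last inequality is the usual estimate for the transport equation $\D\omega=0$. Indeed the field $(u,\theta)$ is tangent to $\pa S$, and $u,\theta,\omega$ are of class $s-1$.
\end{proof}

A first consequence, which does not use the weight, is a continuation criterion.

\begin{corollary}\label{cor:continuation}
Let $\eps$ be fixed. A smooth solution on a bounded interval $[0,T_*)$ which satisfies \eqref{eq:H1} and $a\ge1/L$ extends smoothly beyond $T_*$.
\end{corollary}

\begin{proof}
By \eqref{eq:E0} and Lemma~\ref{lem:good}, the quantity $1+E_0+\|\omega\|_{s-1}^2$ grows at most like $\mathrm{e}^{Ct/\eps}$. Hence $N$ is bounded, which is \eqref{eq:H1} with $s+1$ in place of $s$ and a larger $L$. By induction all the Sobolev norms are bounded. The solution thus has a smooth limit at $T_*$, to which the local theory applies.
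\end{proof}

\begin{proposition}\label{prop:apriori}
For $(M,\eps)$-admissible data, one has $N(t)\le C\mathrm{e}^{Ct}$ as long as \eqref{eq:H1}, $a\ge1/L$ and $D_z\omega\le-1/L$ hold.
\end{proposition}

\begin{proof}
Condition \eqref{eq:H2} is satisfied. Let $E$ be the energy of the unknowns of Lemma~\ref{lem:good}. We write $\nabla^\alpha=\pa^{\alpha_1}\pa_\sigma^{\alpha_2}$ and set
\[
\cE=1+E+\|\omega\|_{s-1}^2+\sum_{|\alpha|=s,\ \alpha_2\ge1}\int_Shm\,|\nabla^\alpha\omega|^2 .
\]
By \eqref{eq:coercive} and the relation $\pa^s\omega=\Omega+\pa^s\zeta\,D_z\omega$,
\begin{equation}\label{eq:control}
N+\sum_{|\alpha|=s}\|\sqrt m\,\nabla^\alpha\omega\|_0\le C\sqrt\cE .
\end{equation}
Since $\cE(0)\le C$, it suffices to prove that $\cE'\le C\cE$. In view of Proposition~\ref{prop:linear} and Lemma~\ref{lem:good}, three terms remain.
\begin{enumerate}
\item \emph{The source $f_\omega=\cB(\omega)$.} The term $l=1$ is a combination of derivatives of order $s$ of $\omega$ with bounded coefficients, up to $O(N)$ in $L^2$. The terms $l\ge2$ are bounded functions times $\pa^{l-1}F\,\pa^{s-l}G$ with $F,G$ of class $s-2$. They are $O(N)$ in $L^2$ by \eqref{eq:product} with $n=s-2\ge4$. Thus $\|\sqrt m\,f_\omega\|_0^2\le C\cE$.

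\item \emph{The integral of $hbW\rho$.} Since $D_zu=\omega+\eps D_x(\eps w)$, we can write
\[
h\rho=\rho_0+\eps\rho_1,\qquad\rho_0=\sum_{l=1}^{s-1}\binom sl\pa^lh\,\pa^{s-l}\omega,\qquad\|\rho_0\|_0+\|\rho_1\|_0\le CN .
\]
The contribution of $\rho_1$ is at most $CN\|\eps W\|_0$. For $\rho_0$ we integrate by parts in $x$:
\[
\int_SbW\rho_0=-\int_S\pa^{s-1}w\;\pa(b\rho_0)-\int_Sb\,\pa^s\zeta\,D_zw\;\rho_0 .
\]
Here $\|\pa^{s-1}w\|_0\le CN$. By \eqref{eq:product}, $\pa\rho_0=s\,\pa h\,\pa^s\omega+O(N)$ in $L^2$. Since $|b|\le C\sqrt m$, \eqref{eq:control} gives $\|\pa(b\rho_0)\|_0\le C\sqrt\cE$. The integral is therefore $O(\cE)$.

\item \emph{The vertical derivatives of $\omega$.} For $|\alpha|=s$ with $\alpha_2\ge1$,
\[
\D\nabla^\alpha\omega=-\sum_{0<\beta\le\alpha}\binom\alpha\beta\bigl(\nabla^\beta u\,\nabla^{\alpha-\beta}\pa\omega+\nabla^\beta\theta\,\nabla^{\alpha-\beta}\pa_\sigma\omega\bigr).
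\]
The terms with $|\beta|=1$ and with $2\le|\beta|\le s-1$ are handled as in the first step. For $\beta=\alpha$ we have $\|\nabla^\alpha u\|_0+\|\nabla^\alpha\theta\|_0\le CN$, because $\alpha_2\ge1$ and $\pa_\sigma\theta$ is of class $s-1$. Hence $\|\sqrt m\,\D\nabla^\alpha\omega\|_0^2\le C\cE$, and we conclude with $|\D m|\le Cm$.\qedhere
\end{enumerate}
\end{proof}

\subsection{Proofs of the uniform lifespan and of the convergence}

\begin{proof}[Proof of Theorem~\ref{thm:uniform}]
Let $L=\max(2M,2/g)$. By Lemma~\ref{lem:pressure}, if $\eps_0$ is small then \eqref{eq:H1} implies $a\ge g/2$. This applies in particular to the initial pressure, defined by \eqref{eq:weak}, so a local solution exists. As long as $t\le1$, \eqref{eq:H1} holds and $D_z\omega\le-1/L$, Proposition~\ref{prop:apriori} gives $N\le C$. Then $|\pa_t\eta|_{s-1}+\|\pa_tv\|_{s-1}\le C$, and $\pa_th$ and $\pa_tD_z\omega$ are uniformly bounded. The three assumed inequalities hold initially with a margin of a factor two. They therefore remain strict up to a time $T$ independent of $\eps$, and Corollary~\ref{cor:continuation} concludes the proof.
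\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:conv}]
Let $L$ be larger than $2M$, $2/g$ and $1+\sup_t(|\bar\eta|_{s-1}+\|\bar u\|_{s-1})$. The constants may now depend on $T$ and on the hydrostatic solution. We work on the largest interval $[0,T_*)\subset[0,T]$ on which the Euler solution is smooth and satisfies
\begin{equation}\label{eq:boot}
\eqref{eq:H1},\qquad D_z\omega\le-1/L,\qquad h\le2\bar h .
\end{equation}
For $\eps_0$ small we have $T_*>0$, and on this interval $a\ge g/2$ and $N\le C$.
\begin{enumerate}
\item \emph{Extension of the hydrostatic solution.} We extend $\bar u$ to $0<\sigma<3$ by a Sobolev extension operator acting in $\sigma$ only. We regard it as a function of the physical variables on $z_b<z<z_b+3\bar h$, and set $\bar w=-D_x\int_{z_b}^z\bar u$. By the equations, $\bar w$ and $D_t\bar u$ are bounded in $H^{s-1}$, and $D_t\bar w$ is bounded in $H^{s-2}$. Let $\bar\D=D_t+\bar uD_x+\bar wD_z$. The residual $R=\bar\D\bar u+g\pa\bar\eta$ is bounded in $W^{2,\infty}$ and vanishes for $z\le\bar\eta$. Hence
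\[
|R|+|D_zR|\le C|\eta-\bar\eta|\qquad\text{for }z_b<z<\eta .
\]

\item \emph{Equations for the difference.} In the domain of the Euler solution, and at the same physical point, we define
\begin{gather*}
U=u-\bar u,\qquad W=w-\bar w,\qquad Y=\eta-\bar\eta,\qquad\Omega=D_zU-\eps^2D_xW,\\
P=p-g\bar\eta-\eps^2Q,\qquad Q=\int_z^\eta\bar\D\bar w\dd z' .
\end{gather*}
They satisfy \eqref{eq:lin} and \eqref{eq:linvort} with $\tilde a=g$, with $r=\rho=f_0=0$, and with
\begin{align*}
f&=(UD_x+WD_z)V-(R+\eps^2D_xQ,\,0),\\
f_\omega&=(UD_x+WD_z)\Omega-D_zR+\eps^2\bar\D D_x\bar w,\\
f_1&=U\pa Y+\bigl[\bar w-\bar u\,\pa\bar\eta\bigr]_{z=\bar\eta}^{z=\eta}.
\end{align*}
Their regularity is sufficient for the integrations by parts in Proposition~\ref{prop:linear}.

\item \emph{Error estimate.} Let $X_j=\|V\|_j+|Y|_j$, so that $X_5\le C$. From $W=-D_x\int_{z_b}^zU$ we get $\|W\|_0\le CX_1$. The quadratic terms in $f,f_\omega,f_1$ are thus bounded in $L^2$ by $CX_1X_4$. By interpolation, $X_1X_4\le CX_0X_5\le CX_0$. Therefore
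\[
\|f\|_0+\|f_\omega\|_0+|f_1|_0\le C(X_0+\eps^2),
\]
and Proposition~\ref{prop:linear} gives $E'\le C(E+\eps^4)$. Comparing the velocities at equal $\sigma$ rather than at equal $z$ changes their difference by $O(|Y|_j)$ in $H^j$, for $j=0,1$. Hence $E(0)\le C\delta^2$, and \eqref{eq:rate} holds on $[0,T_*)$.

\item \emph{Conclusion.} Interpolating \eqref{eq:rate} with the $H^s$ bounds, we get
\[
|\eta-\bar\eta|_{s-1}+\|u-\bar u\|_{s-1}\le C(\delta+\eps^2)^{1/s},
\]
while $\|\eps w\|_{s-1}\le C\eps$. For $\eps_0$ small, the inequalities \eqref{eq:boot} then hold with a uniform margin. By Corollary~\ref{cor:continuation}, the solution exists and satisfies them on $[0,T]$.\qedhere
\end{enumerate}
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:fixed}]
We may assume that $u_0$ is concave in $z$. The data are then $(M,\eps)$-admissible for a fixed $M$ and all small $\eps$. By Theorem~\ref{thm:uniform} and Lemma~\ref{lem:pressure}, $(\eta,u)$ is bounded in $H^s$ and its time derivative is bounded in $H^{s-1}$, on a fixed interval $[0,T]$. A subsequence converges in $C([0,T];H^{s-1})$. Since $\|p-g\eta\|_{s-2}\le C\eps$, the limit solves the Benney system. It satisfies the assumptions of Theorem~\ref{thm:conv} with a larger $M$.
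\end{proof}

\section{Nonlinear instability}\label{sec:failure}

The aim of this section is to prove Theorem~\ref{thm:failure}. We follow the method of Grenier \cite{Grenier2}, and we use the good unknowns of the previous section to handle the free boundary. Until the last step we take $\eps=1$, $z_b=0$ and $s=6$. The estimates of Section~\ref{sec:uniform} hold for any horizontal period.

\subsection{Approximate solutions}

We describe a flow by $(h,\psi,p)$, where $v=(D_z\psi,-D_x\psi)$. It is then divergence-free, and the boundary conditions follow from the linear constraints
\begin{equation}\label{eq:constraints}
\psi|_{\sigma=0}=0,\qquad\pa_th+\pa\psi|_{\sigma=1}=0,\qquad p|_{\sigma=1}=gh .
\end{equation}
The remaining equation is $\mathcal M(h,\psi,p):=\D v+\nabla_1p=0$. The expression $\mathcal M$ is a polynomial in $\sigma$, $h^{-1}$ and the derivatives of the unknowns. The shear flow is $(1,\int_0^\sigma\cU,g)$.

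We write a perturbation of it as $(Y,\Psi+\sigma\cU Y,P)$ and set $(U,W)=(\pa_\sigma\Psi,-\pa\Psi)$. The linearized problem with a source $(F_1,F_2)$ is
\begin{equation}\label{eq:shear}
\left\{
\begin{gathered}
(\pa_t+\cU\pa)U+\cU'W+\pa P=F_1,\qquad(\pa_t+\cU\pa)W+\pa_\sigma P=F_2,\\
(\pa_t+\cU\pa)Y=W\ \text{ and }\ P=gY\ \text{ at }\sigma=1,\qquad\Psi|_{\sigma=0}=0 .
\end{gathered}
\right.
\end{equation}
For the Fourier mode $\mathrm{e}^{i\xi x}$, $\xi\in\R$, the function $\Psi$ is determined by $\Omega=\Psi''-\xi^2\Psi$ and $U_1=\Psi'(1)$. Then \eqref{eq:shear} is equivalent to
\begin{align*}
\pa_t\Omega&=-i\xi(\cU\Omega-\cU''\Psi)+\pa_\sigma F_1-i\xi F_2,\\
\pa_tU_1&=-i\xi\bigl(\cU(1)U_1-\cU'(1)\Psi(1)+gY\bigr)+F_1(1),\\
\pa_tY&=-i\xi\bigl(\cU(1)Y+\Psi(1)\bigr),
\end{align*}
the pressure being recovered by integrating the equation for $W$ from the surface.

The generator $\mathcal L_\xi$ of this system is bounded on $H^n(0,1)\times\C^2$ for every $n$. It is a compact perturbation of $\operatorname{diag}(-i\xi\cU,0,0)$, so its spectrum outside $i\R$ consists of eigenvalues. These are the numbers $-i\xi c$ for which \eqref{eq:rayleigh}--\eqref{eq:rayleigh_bc} has a nontrivial solution with $k=|\xi|$ and $\Im c\ne0$. The eigenvectors are smooth. They have $Y\neq0$, since otherwise $\Psi(1)=\Psi'(1)=0$.

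The energy identity for \eqref{eq:shear} bounds the real parts of the eigenvalues by $\frac12\max|\cU'|$. Their supremum $\gamma_*$ over all $\xi$ is therefore finite, and it is positive because $\cU$ is unstable. We fix $k>0$ and an eigenvalue of $\mathcal L_k$ with real part $\gamma>\gamma_*/2$, and we work with the period $2\pi/k$. We also fix $\gamma'\in(\gamma_*,2\gamma)$. Since $\mathcal L_\xi$ is bounded,
\begin{equation}\label{eq:semigroup}
\|\mathrm{e}^{t\mathcal L_\xi}\|\le C_{\xi,n}\,\mathrm{e}^{\gamma't}\qquad\text{for }t\ge0 .
\end{equation}

Let $(h_1,\psi_1,p_1)$ be the real part of the growing mode. For $J\ge2$ and $\delta>0$ we set
\[
(h^*,\psi^*,p^*)=\Bigl(1,\int_0^\sigma\cU,\,g\Bigr)+\sum_{j=1}^J\delta^j(h_j,\psi_j,p_j).
\]
The terms $j\ge2$ are chosen to satisfy \eqref{eq:constraints} and to cancel the coefficient of $\delta^j$ in $\mathcal M$. Each of them solves \eqref{eq:shear}, with $Y=\Psi=0$ at $t=0$. Its source is a sum of products of derivatives of earlier terms, whose indices add up to $j$. Only finitely many frequencies occur, and $\gamma'<j\gamma$. By induction, Duhamel's formula and \eqref{eq:semigroup} show that $(h_j,\psi_j,p_j)$ is $O(\mathrm{e}^{j\gamma t})$ with all its derivatives. Hence the residual $R=\mathcal M(h^*,\psi^*,p^*)$ satisfies
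\begin{equation}\label{eq:residual}
\|R\|_s\le C_J(\delta\mathrm{e}^{\gamma t})^{J+1}
\end{equation}
as long as $\delta\mathrm{e}^{\gamma t}$ is small.

\subsection{Control of the remainder}

Let $(h,v,p)$ be the exact solution with the same initial surface and velocity. The quantities attached to the approximate solution carry a star, and we put $X=|h-h^*|_s+\|v-v^*\|_s$.

\begin{lemma}\label{lem:remainder}
There exist $\mu,\gamma_1,C>0$, independent of $J$ and $\delta$, with the following property. As long as $X\le\mu$ and $(h^*,\psi^*,p^*)$ is within $\mu$ of the shear flow in $C^{10}_{t,x,\sigma}$, the exact solution remains smooth and
\[
X(t)^2\le C\int_0^t\mathrm{e}^{2\gamma_1(t-\tau)}\|R(\tau)\|_s^2\dd\tau .
\]
\end{lemma}

\begin{proof}
For $\mu$ small, \eqref{eq:H1} holds and $N\le C$. Let $\tilde X=X+\|R\|_s$. The function $p^*-gh^*$ satisfies the starred version of \eqref{eq:weak}, with $F^*+R$ in place of $F^*$. We subtract the two weak formulations and apply Lemma~\ref{lem:elliptic}, which gives $\|p-p^*\|_s\le C\tilde X$. In particular $a\ge g/2$ for $\mu$ small, and Corollary~\ref{cor:continuation} applies.

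Let $(V,P,Y)$ be the good unknowns of Lemma~\ref{lem:good}. By the same computation, $(V^*,P^*,Y^*)$ satisfies the starred version of \eqref{eq:lin}, with $R^\sharp$ added to $f^*$. Consider
\[
V-V^*,\qquad Y-Y^*,\qquad\tilde P=P-P^*+(D_zp-D_z^*p^*)Y^* .
\]
The last term of $\tilde P$ is $O(\tilde X)$ in $H^1$. It is chosen so that $\tilde P=a(Y-Y^*)$ at $\sigma=1$. These three functions satisfy \eqref{eq:lin} around the exact solution, with $f_0=0$ and $\|\tilde P\|_0\le C\tilde X$. The other sources are $O(\tilde X)$ in $L^2$, because they consist of the following terms:
\begin{itemize}
\item $R^\sharp$, and the gradient of the last term of $\tilde P$;
\item differences of coefficients multiplied by derivatives of the approximate solution, such as $(\D-\D^*)V^*$;
\item the differences $f-f^*$, $r-r^*$ and $f_1-f_1^*$. These are estimated by \eqref{eq:product}, since each function of class $s-1$ in the proof of Lemma~\ref{lem:good} differs from its starred version by $O(\tilde X)$ in $H^{s-1}$.
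\end{itemize}
Since $\eps=1$, \eqref{eq:E0} shows that the energy $E_0$ of these differences satisfies $E_0'\le C\tilde X^2$.

By the equations, $\pa_t(h-h^*)$, $\pa_t(v-v^*)$ and
\[
\D(\omega-\omega^*)=-(\D-\D^*)\omega^*-(D_z^*R_1-D_x^*R_2)
\]
are $O(\tilde X)$ in $H^{s-1}$. Thus the quantity
\[
\cE=E_0+|h-h^*|_{s-1}^2+\|v-v^*\|_{s-1}^2+\|\omega-\omega^*\|_{s-1}^2
\]
satisfies $\cE'\le C\tilde X^2$ and $\cE(0)=0$. It controls $|h-h^*|_s^2$ and $\|\pa^s(v-v^*)\|_0^2$. Subtracting the two versions of \eqref{eq:normal} and using \eqref{eq:interp}, we get $X^2\le C\cE$. Gronwall's lemma concludes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:failure}]
We fix $J$ such that $(J+1)\gamma>\gamma_1$. By \eqref{eq:residual}, $X\le C_J(\delta\mathrm{e}^{\gamma t})^{J+1}$ as long as the assumptions of Lemma~\ref{lem:remainder} hold. If $\kappa_0$ is small, they hold up to the time $T_\delta$ defined by $\delta\mathrm{e}^{\gamma T_\delta}=\kappa_0$. We have $|h_1(t)|_0=c_1\mathrm{e}^{\gamma t}$ with $c_1>0$, so for $\kappa_0$ small and independent of $\delta$,
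\[
|h(T_\delta)-1|_0\ge c_1\kappa_0-C_J\kappa_0^2\ge c_1\kappa_0/2 .
\]

Now let $\eps=k/l$, where $l$ is a large integer. The functions $(\eta,u,\eps^{-1}w,p)$, evaluated at $(t/\eps,x/\eps,z)$, solve \eqref{eq:euler} and have the period $2\pi/l$. Their initial distance to the shear flow in $H^n$ is at most $C_n\delta\eps^{-n-1}$. We choose $\delta=\eps^{2n+2}$ and $t_\eps=\eps T_\delta$, which gives the first two inequalities. The function $\eta-1$ has zero mean by conservation of mass, and its period is $2\pi/l$. Hence $|\pa\eta|_0\ge l\,|\eta-1|_0$, which gives the third one.
\end{proof}

\section{Spectrum of shear flows}\label{sec:spectrum}

It remains to determine which profiles are unstable. The monotonic case is known.

\begin{theorem}[Liu and Zeng \cite{LZ}]\label{thm:LZ}
Let $\cU$ be smooth with $\cU'\ne0$ on $[0,1]$. If $\cU''$ has a simple zero in $(0,1)$, or if $\cU'\cU''>0$ at $z=0$ or at $z=1$, then $\cU$ is unstable.
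\end{theorem}

\subsection{Non-monotonic profiles}

Renardy and Renardy \cite{RR} pointed out, in a study of particular profiles such as the Poiseuille flow, that with a free surface unstable modes can emerge from an extremal value of the velocity. We show that this is a general fact. The extremum need not be global, so there may be further critical layers below it.

\begin{theorem}\label{thm:nonmono}
Let $\cU\in C^\infty([0,1])$ have critical points, and let $z_*$ be the largest one. Assume that $z_*<1$ and $\cU''(z_*)\ne0$. Assume also that every other point where $\cU=\cU(z_*)$ lies in $(0,1)$ and is not critical. Then $\cU$ is unstable for all $g>0$ outside a discrete set. This set is empty if the value $\cU(z_*)$ is taken only at $z_*$.
\end{theorem}

For $\Im c>0$, let $\Psi$ solve \eqref{eq:rayleigh} with $\Psi'(0)=1$, and set
\[
\chi=\frac{\Psi}{\cU-c},\qquad\varphi=(\cU-c)\Psi'-\cU'\Psi .
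\]
Then
\begin{equation}\label{eq:first_order}
\chi'=\frac{\varphi}{(\cU-c)^2},\qquad\varphi'=k^2(\cU-c)^2\chi,
\end{equation}
and \eqref{eq:rayleigh_bc} becomes $\varphi(1)=g\chi(1)$. We first recall the classical behavior at simple critical layers.

\begin{lemma}\label{lem:layer}
Let $c_0\in\R$, and assume that the zeros of $\cU-c_0$ in $[0,z_1]$ are simple and interior. As $c\to c_0$ with $\Im c>0$, the functions $\Psi$ and $\varphi$ converge uniformly on $[0,z_1]$, locally uniformly in $k\in\C$. The limits satisfy $\varphi=-\cU'\Psi$ at the zeros.
\end{lemma}

\begin{proof}
Let $\ell(z)=\int_0^z\cU''/(\cU-c)$. Near each zero, an integration by parts shows that $\ell-(\cU''/\cU')\log(\cU-c)$ converges uniformly. So $\ell$ converges in $L^2$, and $(\cU-c)\ell$ converges uniformly to a function which vanishes at the zeros. With $\Phi=\Psi'-\ell\Psi$ we have
\[
\Psi'=\ell\Psi+\Phi,\qquad\Phi'=(k^2-\ell^2)\Psi-\ell\Phi .
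\]
The coefficients converge in $L^1$, so $(\Psi,\Phi)$ converges uniformly. It remains to write $\varphi=(\cU-c)(\Phi+\ell\Psi)-\cU'\Psi$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:nonmono}]
Instability is preserved when a constant is added to $\cU$ or its sign is changed. We may thus assume $\cU(z_*)=0$ and $\cU''(z_*)>0$, so that $\cU'>0$ on $(z_*,1]$. We first suppose $z_*>0$, and fix $z_-\in(0,z_*)$ such that $\cU'<0$ on $[z_-,z_*)$. Then $y=\operatorname{sign}(z-z_*)\sqrt{\cU}$ is a smooth coordinate on $[z_-,1]$, and $\mathrm{d}z=j(y)\dd y$ with $j>0$. We put $d=|y|+|c|^{1/2}$, so that $|\cU-c|\le d^2$. In the first three steps $c\to0$ with $\Im c>0$. All the estimates are uniform in $\arg c$ and locally uniform in $k$.
\begin{enumerate}
\item \emph{The singular integrals.} Let
\[
I_-(z)=\int_{z_-}^z\frac{\mathrm{d}z'}{(\cU-c)^2},\qquad I_+(z)=\int_z^1\frac{\mathrm{d}z'}{(\cU-c)^2},\qquad I=I_-+I_+ .
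\]
We claim that
\begin{equation}\label{eq:I}
|(\cU-c)I_\pm|\le C/d\quad\text{where }\pm y\ge0,\qquad|c|^{3/2}|I|\to\pi j(0)/2 .
\end{equation}
Write $y=|c|^{1/2}\tau$ and $c=|c|\lambda^2$, with $\lambda$ in the first quadrant. Then $|c|^{3/2}I_+$ is an integral of $j(|c|^{1/2}\tau)(\tau^2-\lambda^2)^{-2}$. For $\tau\ge2$ it is $O(\tau^{-3})$. On $[0,2]$ the integrand is $F(\tau)(\tau-\lambda)^{-2}$, where $F$ is bounded in $C^2$, and
\[
\int_\tau^2\frac{F}{(\tau'-\lambda)^2}\dd\tau'=\Bigl[F'\log(\tau'-\lambda)-\frac{F}{\tau'-\lambda}\Bigr]_\tau^2-\int_\tau^2F''\log(\tau'-\lambda)\dd\tau'=O\Bigl(\frac{\|F\|_{C^2}}{|\tau-\lambda|}\Bigr).
\]
This gives the bound on $I_+$, and the one on $I_-$ is symmetric. The same estimates at $\tau=0$, applied to $j-j(0)$, show that $|c|^{3/2}I=j(0)\int_\R(\tau^2-\lambda^2)^{-2}\dd\tau+o(1)$. The last integral has modulus $\pi/2$.

\item \emph{Below $z_*$.} By Lemma~\ref{lem:layer}, $\chi(z_-)$ and $\varphi(z_-)$ converge. On $[z_-,z_*]$ let $\Xi=\chi-\varphi I_-$. Then $\varphi'=k^2(\cU-c)^2(\Xi+\varphi I_-)$ and $\Xi'=-I_-\varphi'$, so \eqref{eq:I} gives
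\begin{equation}\label{eq:ode}
|\varphi'|\le C(d^4|\Xi|+d|\varphi|),\qquad|\Xi'|\le C(d|\Xi|+d^{-2}|\varphi|).
\end{equation}
Since $d$ is decreasing, Gronwall's lemma bounds $|\varphi|+d^2|\Xi|$. Hence $|\varphi'|\le C$ and $\Xi(z_*)=O(|c|^{-1})=o(|I|)$.

System \eqref{eq:first_order} is regular at $c=0$ on compact subsets of $[z_-,z_*)$. With the Lipschitz bound on $\varphi$, this shows that $\varphi(z_*)$ converges to a limit $\varphi_*(k)$, which is an entire function of $k$. We have $\varphi_*(0)=\cU(0)\ne0$, so its zeros are isolated. If $\cU>0$ on $[0,z_*)$, then for $c=0$ and real $k$ the functions $\chi$ and $\varphi$ are nondecreasing. In this case $\varphi_*\ge\cU(0)>0$ on $\R$.

\item \emph{Above $z_*$.} From now on $k>0$. On $[z_*,1]$ let $\hat\varphi=\varphi/I$ and $\hat\Xi=(\chi+\varphi I_+)/I$. These functions also satisfy \eqref{eq:ode}, and
\[
\hat\Xi(z_*)=\varphi(z_*)+\Xi(z_*)/I\to\varphi_*(k),\qquad\hat\varphi(z_*)=O(|c|^{3/2}).
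\]
Now $d$ is increasing, and Gronwall's lemma bounds $|\hat\Xi|+d^{-2}|\hat\varphi|$. Hence
\begin{equation}\label{eq:above}
|\hat\Xi'|\le C,\qquad|\hat\varphi'|\le Cd^3 .
\end{equation}
Along a subsequence, $(\hat\Xi,\hat\varphi)$ converges uniformly, and the limit of $\hat\varphi$ is $O(y^4)$. Then $\chi/I=\hat\Xi-\hat\varphi I_+$ converges locally uniformly on $(z_*,1]$. Its limit tends to $\varphi_*(k)$ at $z_*$, because $I_+=O(y^{-3})$ for $c=0$. By \eqref{eq:first_order} this limit is $\varphi_*(k)\chi_k$, where $\chi_k\ge1$ is the unique continuous solution of
\[
\chi_k(z)=1+k^2\int_{z_*}^z\frac1{\cU(z')^2}\int_{z_*}^{z'}\cU^2\chi_k\dd z''\dd z' .
\]
The limit does not depend on the subsequence. Therefore, uniformly on compact intervals where $\varphi_*\ne0$,
\[
\cD(k,c):=\frac{\varphi(1)}{\chi(1)}\longrightarrow\cD_0(k):=\frac{\cU(1)^2\chi_k'(1)}{\chi_k(1)}=\min_{\phi(1)=1}\int_{z_*}^1\cU^2\bigl((\phi')^2+k^2\phi^2\bigr)\dd z .
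\]
The last formula shows that $\cD_0$ is an increasing homeomorphism of $(0,\infty)$. We exclude the discrete set of values of $g$ which are the images by $\cD_0$ of the positive zeros of $\varphi_*$. For any other $g$, there is an interval $[k_1,k_2]\subset(0,\infty)$ on which $\varphi_*\ne0$ and such that $\cD_0(k_1)<g<\cD_0(k_2)$. For $|c|=\nu$ small, $\cD$ is then continuous and
\begin{equation}\label{eq:real_part}
\Re\cD(k_1,c)<g<\Re\cD(k_2,c).
\end{equation}

\item \emph{Sign of the imaginary part.} Let $k\in[k_1,k_2]$. The sign of $\Im\cD$ is that of $\Im(\varphi\bar\chi)(1)$. For $c=i\nu$, \eqref{eq:first_order} and the previous step give
\[
\Im(\varphi\bar\chi)(1)=\Im(\varphi\bar\chi)(z_-)-2\nu\int_{z_-}^1\cU\bigl(|\chi'|^2+k^2|\chi|^2\bigr)\dd z\le C-\frac{\nu|I|^2}{C}.
\]
This is negative for $\nu$ small, since $|I|^2$ is of order $\nu^{-3}$.

Next we let $c=\nu\mathrm{e}^{i\vartheta}$ and $\vartheta\to0$, with $\nu$ small and fixed. The zeros of $\cU-\nu$ are simple and interior, so Lemma~\ref{lem:layer} applies on $[0,1]$. We integrate the identity
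\[
\Im(\Psi'\bar\Psi)'=\frac{\Im c\;\cU''|\Psi|^2}{|\cU-c|^2}
\]
over $[z_-,1]$ and pass to the limit. For real $c$ we have $\Im(\varphi\bar\chi)=\Im(\Psi'\bar\Psi)$ at $z=1$, so we obtain
\[
\Im(\varphi\bar\chi)(1)=\Im(\Psi'\bar\Psi)(z_-)+\pi\sum_{y=\pm\sqrt\nu}\frac{\cU''|\varphi|^2}{|\cU'|^3}.
\]
The first term is bounded independently of $\nu$. By the second step and \eqref{eq:above}, $|\varphi'|\le C$ for $|y|\le\sqrt\nu$. So $\varphi$ is close to $\varphi_*(k)\ne0$ at the two zeros, and the sum is at least $\nu^{-3/2}/C$. Hence, for $\nu$ small, there is $\vartheta_0\in(0,\pi/2)$ such that for all $k\in[k_1,k_2]$
\begin{equation}\label{eq:imag_part}
\Im\cD(k,i\nu)<0<\Im\cD(k,\nu\mathrm{e}^{i\vartheta_0}).
\end{equation}

\item \emph{Conclusion.} By \eqref{eq:real_part}, \eqref{eq:imag_part} and the Poincar\'e--Miranda theorem, the function $(k,\vartheta)\mapsto\cD(k,\nu\mathrm{e}^{i\vartheta})-g$ has a zero in $[k_1,k_2]\times[\vartheta_0,\pi/2]$. This is an unstable mode.
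\end{enumerate}
If $z_*=0$, we take $z_-=0$ and normalize $\Psi$ by $\varphi(0)=1$. The second step is then void, $\varphi_*=1$, and the limit in \eqref{eq:I} is halved. The rest of the proof is unchanged, with a single zero in the fourth step.
\end{proof}

\subsection{Classification of the profiles}

\begin{proof}[Proof of Theorem~\ref{thm:dichotomy}]
A profile satisfying \eqref{eq:criterion} is not unstable. Otherwise, up to the symmetry $(x,u)\mapsto(-x,-u)$, the data given by Theorem~\ref{thm:failure} with $n=s+2$ would be $(M,\eps)$-admissible for a fixed $M$, and they would contradict Theorem~\ref{thm:conv}.

Suppose that $\cU''$ does not vanish. Then \eqref{eq:criterion} is equivalent to $\cU'(1)\cU''(1)\le0$. If $\cU'(1)\cU''(1)>0$ and $\cU$ has no critical point, Theorem~\ref{thm:LZ} applies. If $\cU'(1)\cU''(1)>0$ and $\cU$ has a critical point, this point is a strict global extremum, and Theorem~\ref{thm:nonmono} applies for every $g$. This proves the second statement.

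The condition $\cU'\cU''<0$ is open. For fixed $k$, the function $c\mapsto\varphi(1)-g\chi(1)$ is holomorphic in the upper half-plane and depends continuously on $\cU$. It is not identically zero, being equivalent to $-c\cosh k$ at infinity. By Hurwitz' theorem its zeros persist, so instability is an open condition too.

For the density, it suffices to consider profiles such that $\cU'$ and $\cU''$ have only simple and interior zeros, and such that the critical values differ from each other and from $\cU(0)$. Indeed these profiles are dense. If $\cU'$ does not vanish, then either $\cU'\cU''<0$ on $[0,1]$, or $\cU$ is unstable by Theorem~\ref{thm:LZ}. If $\cU'$ vanishes somewhere, Theorem~\ref{thm:nonmono} applies. The profile $\tau\cU$ is unstable for the gravity $g$ if and only if $\cU$ is unstable for the gravity $g/\tau^2$. Hence $\tau\cU$ is unstable for values of $\tau$ arbitrarily close to $1$.
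\end{proof}

\appendix

\section{Appendix}\label{sec:appendix}

We write $\nabla^\alpha=\pa^{\alpha_1}\pa_\sigma^{\alpha_2}$.

\begin{lemma}
If $n\ge4$, $|\alpha|,|\beta|\le n$ and $|\alpha|+|\beta|\le n+1$, then
\begin{equation}\label{eq:product}
\|\nabla^\alpha F\,\nabla^\beta G\|_0\le C\bigl(\|F\|_n\|G\|_{n-1}+\|F\|_{n-1}\|G\|_n\bigr).
\end{equation}
For all $n\ge1$ and $\mu>0$,
\begin{equation}\label{eq:interp}
\|\pa F\|_{n-1}\le\mu\|\pa_\sigma F\|_{n-1}+C_\mu\|\pa^nF\|_0 .
\end{equation}
\end{lemma}

\begin{proof}
We may assume $|\beta|\le|\alpha|$. If $|\beta|\le n-3$, we use $H^2(S)\subset L^\infty(S)$ for the second factor. Otherwise $|\beta|=n-2$ and $|\alpha|\le n-1$, and we use $H^1(S)\subset L^4(S)$ for both factors. Inequality \eqref{eq:interp} follows by Fourier series in $x$ from the one-dimensional inequality
\[
|\xi|^{n-j}\|\phi^{(j)}\|_{L^2(0,1)}\le\mu\|\phi^{(n)}\|_{L^2(0,1)}+C_\mu|\xi|^n\|\phi\|_{L^2(0,1)},
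\]
valid for $0\le j<n$ and $|\xi|$ bounded away from zero.
\end{proof}

The next estimate is uniform in $\eps$, like the elliptic estimates of \cite{AL}.

\begin{lemma}\label{lem:elliptic}
Let $A$ be a smooth symmetric matrix field on $\bar S$ with $A\ge1/C_0$ and $\|A\|_3\le C_0$. Let $q$ and $G$ be smooth, with $q|_{\sigma=1}=0$, and let $X=(\pa q,\eps^{-1}\pa_\sigma q)$ with $0<\eps\le1$. Assume that
\[
\int_S(AX-G)\cdot(\pa\phi,\eps^{-1}\pa_\sigma\phi)=0\qquad\text{whenever }\phi|_{\sigma=1}=0 .
\]
Then $\|X\|_0\le C\|G\|_0$ and, for $n\ge1$,
\[
\|X\|_n\le C\bigl(\|G\|_n+(1+\|A\|_n)\|X\|_{n-1}\bigr),
\]
where $C$ depends only on $C_0$ and $n$.
\end{lemma}

\begin{proof}
The first bound follows from the choice $\phi=q$. Let $Z$ be the quantity in parentheses. For $|\alpha|\le n$, Sobolev embeddings give $\|[\nabla^\alpha,A]X\|_0\le CZ$. The choice $\phi=\pa^{2n}q$ then yields $\|\pa^nX\|_0\le CZ$. Moreover
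\[
\pa_\sigma X_1=\eps\pa X_2,\qquad\pa_\sigma(AX-G)_2=-\eps\pa(AX-G)_1 .
\]
Since $A_{22}\ge1/C_0$, these relations give $\|\pa_\sigma X\|_{n-1}\le C(\|\pa X\|_{n-1}+Z)$. We conclude with \eqref{eq:interp}.
\end{proof}

\end{document}
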